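\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\FG}{\mathbb F}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Hc}{H^{\rm contact}}
\newcommand{\Hs}{H^{\rm string}}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
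\newcommand{\bE}{\mathbf E}
\newcommand{\bL}{\mathbf L}
\newcommand{\bR}{\mathbf R}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bl}{\boldsymbol\lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title{Knot contact homology and string topology in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cieliebak, Ekholm, Latschev and Ng identified knot contact homology in degree $0$ with a string homology group, by counting holomorphic disks with boundary on the zero section and the conormal bundle. We construct a string complex in all degrees and prove that the same disks give an isomorphism in every degree. We compute both sides over the integers in terms of the knot group, and deduce that fully noncommutative knot contact homology in degrees $0$ and $1$ determines the knot. For a submanifold of any codimension at least two in any manifold, we identify string homology with the wrapped Floer homology of a linking disk.
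\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A submanifold $K$ of a manifold $Q$ has a conormal bundle $L_K\subset T^*Q$, which is Lagrangian, and a unit conormal bundle $\Lambda_K\subset S^*Q$, which is Legendrian. When $K$ is a framed oriented knot in $\R^3$, the Legendrian contact homology of $\Lambda_K$ is the \emph{knot contact homology} $\Hc_*(K)$. We use the fully noncommutative version with $U=1$. It is the homology of a differential graded (dg) ring $\cA$, freely generated by the Reeb chords over
\[
 R=\Z[\lambda^{\pm1},\mu^{\pm1}].
\]
The longitude $\lambda$ and the meridian $\mu$ commute with each other but not with the chords. Following \cite{CELN}, we call a ring with a homomorphism from $R$ an \emph{$R$-NC-algebra}.

Cieliebak, Ekholm, Latschev and Ng \cite{CELN} introduced a complex $C_*(\Sigma)$ of broken strings in $\R^3\cup L_K$, whose differential includes string coproducts. They defined a chain map $\Phi$ to this complex by means of holomorphic disks with boundary on $\R^3\cup L_K$, and proved the following.

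\begin{thm}[{\cite[Theorem 1.2]{CELN}}]\label{thm:old}
The map $\Phi$ induces an isomorphism $\Hc_0(K)\cong H_0(\Sigma)$.
\end{thm}

They left open the extensions to higher degrees and to other ambient manifolds. Several descriptions of the whole dg ring have appeared since. Berest, Eshmatov and Yeung \cite{BEY} obtain it from a homotopy closure of a braid action, and the first version of \cite{Ye} expresses it as a homotopy pushout of chain algebras. The results of \cite{GPS,AE} relate such dg rings to sheaves, and Asplund \cite{As} treats the cotangent fiber stopped at $\Lambda_K$. On the string side, Okamoto \cite{Ok} defined a theory with real coefficients and conjectured an isomorphism in all degrees. As far as we know, Theorem~\ref{thm:old} has not been extended to any positive degree, and the higher homology of $\cA$ has not been computed for general knots.

The complex $C_*(\Sigma)$ contains generic chains only up to dimension two, and only products of these in higher dimensions. For this reason Theorem~\ref{thm:old} is false as it stands in degree two (Remark~\ref{rem:two}). We define a string complex $\cS(Q,K)$ with chains of all dimensions, and write $\Hs_*(Q,K)$ for its homology, or $\Hs_*(K)$ if $Q=\R^3$. Our main result is:

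\begin{thm}\label{thm:main}
For every framed oriented knot $K\subset\R^3$ there is an isomorphism of graded $R$-NC-algebras
\[
 \Hc_*(K)\cong\Hs_*(K)
\]
in all degrees. It is induced by a homomorphism from $\cA$ to a dg ring quasi-isomorphic to $\cS(\R^3,K)$, defined by counting holomorphic disks with boundary on $\R^3\cup L_K$. Moreover, $\Phi$ induces an isomorphism $\Hc_1(K)\cong H_1(\Sigma)$.
\end{thm}

String homology can be computed completely. Let $\pi=\pi_1(\R^3\setminus K)$, and let $\Z\pi\langle x\rangle$ be the free product of $\Z\pi$ with the polynomial ring on a generator $x$ of degree $1$. This generator comes from the sphere at infinity.

\begin{prop}[see Proposition~\ref{prop:model}]\label{prop:answer}
If $K$ is knotted, then
\[
 \Hs_*(K)\cong R+(1-\mu)\,\Z\pi\langle x\rangle\subset\Z\pi\langle x\rangle .
\]
For every knot and every $k\ge1$, the group $\Hs_k(K)$ is isomorphic to $(\Z\pi)^{\otimes(k+1)}$.
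\end{prop}

The degree zero part of this formula is \cite[Proposition 2.21]{CELN}. The degree one part has the following consequence.

\begin{cor}[see Section~\ref{ss:complete}]\label{cor:complete}
The $R$-NC-algebra $\Hc_0(K)$, together with the bimodule $\Hc_1(K)$, determines the framed oriented knot $K$. Without the map from $R$, they determine the knot up to mirroring and reversal of orientation.
\end{cor}

Shende \cite{Sh} proved that $\Lambda_K$ determines $K$. Ekholm, Ng and Shende \cite{ENS} proved the same for an enhancement of knot contact homology, which uses an additional cotangent fiber and an additional product. Corollary~\ref{cor:complete} needs no enhancement.

For other pairs $(Q,K)$ we combine our description of $\cS(Q,K)$ with the work of Ganatra, Pardon and Shende.

\begin{thm}[see Section~\ref{ss:general}]\label{thm:general}
Let $K$ be a closed connected real analytic submanifold of codimension at least two in a connected real analytic manifold $Q$. Then $\Hs_*(Q,K)$ is isomorphic, as a graded ring, to the wrapped Floer homology of a linking disk of $\Lambda_K$ in $T^*Q$ stopped at $\Lambda_K$, with the conventions of \cite{GPS}.
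\end{thm}

Asplund and Ekholm \cite[Theorems 1.1 and 1.2]{AE} identify this Floer homology with Legendrian contact homology with loop space coefficients, for Weinstein manifolds and stops with vanishing first Chern class. In their setting, Theorem~\ref{thm:general} therefore extends the isomorphism of Theorem~\ref{thm:main} to all codimensions at least two and to closed ambient manifolds.

\medskip
{\bf Organization of the paper.}
Section~\ref{sec:string} defines and computes string homology. It contains the proofs of Proposition~\ref{prop:answer} and Theorem~\ref{thm:general}, and derives Corollary~\ref{cor:complete} from Theorem~\ref{thm:main}. Section~\ref{sec:road} outlines the proof of Theorem~\ref{thm:main}, which fills Sections~\ref{sec:braid} to~\ref{sec:iso}.

\medskip
{\bf Extensions.}
We do not treat the variable $U$; see \cite{WZ} for a skein-theoretic description of the abelianized degree zero part with $U$. We do not decide whether $\Hc_0(K)$ alone determines $K$, and we do not compare $\cS(Q,K)$ with the complex of \cite{Ok}. The isomorphism in Theorem~\ref{thm:general} is not constructed by a count of disks.

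\section{String homology via marked loops}\label{sec:string}

\subsection{The string complex}
Let $K$ be a closed connected submanifold of codimension at least two in a connected manifold $Q$. Let $N$ be an open tubular neighborhood of $K$, put $M=Q\setminus K$, and fix $x_0\in N\cap M$. We write $\Om$ for spaces of continuous Moore loops based at $x_0$.

For a singular simplex $\sigma\colon\Delta^j\to\Om Q$ and $\ell\ge0$, consider the compact space of \emph{marked loops}
\[
 X^\ell_\sigma=\{(y;t_1\le\dots\le t_\ell)\mid y\in\Delta^j,\ \sigma_y(t_i)\in K\text{ for all }i\}.
\]

\begin{definition}
A \emph{weight} on $\sigma$ is a locally constant function $f\colon X^\ell_\sigma\to\Z$ which vanishes wherever two marks coincide. It is \emph{admissible} if it vanishes unless $\sigma_y([0,t_1])\subset N$. For $\ell=0$ the condition refers to the whole loop $\sigma_y$.

The complex $\widehat\cS$ is the direct sum over all $\sigma$ and $\ell$ of the groups of weights, modulo pullbacks to degenerate simplices. The pair $(\sigma,f)$ has degree $j-\ell$. The differential is $\p+(-1)^j\delta$, where $\p$ is the alternating sum of the restrictions to the faces and
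\[
 (\delta f)(y;t_0,\dots,t_\ell)=\sum_i(-1)^if(y;t_0,\dots,\widehat{t_i},\dots,t_\ell).
\]
The \emph{string complex} $\cS=\cS(Q,K)$ is the subcomplex of admissible weights.
\end{definition}

To multiply $(\sigma,f)$ and $(\sigma',f')$, concatenate the loops over $\Delta^j\times\Delta^{j'}$ and use the shuffle triangulation and the Koszul sign. The new weight is $ff'$ if the first $\ell$ marks lie on the first loop and the others on the second, and is zero otherwise. It is locally constant because $x_0\notin K$. This makes $\cS\subset\widehat\cS$ dg rings. Unmarked loops in $N\cap M$ give a homomorphism $C_*(\Om(N\cap M))\to\cS$.

\begin{remark}
Here is the dictionary with \cite{CELN}; it is not used in the proofs. A marked loop stands for a broken string which runs in $N$ until the first mark, continues in $Q$, and has a short $N$-string at each later mark. If $K$ has codimension two and $\sigma$ is smooth and generic, then the support of $f$ is a family of such strings of dimension $j-\ell$. The operator $\delta$ cuts a string wherever it meets $K$, as do the coproducts $\delta_Q$ and $\delta_N$ of \cite{CELN}. Since we retain the ambient simplex, we need no transversality. The device of marking intersection points is modeled on Vassiliev's resolutions of discriminants \cite{Va}.
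\end{remark}

\subsection{Homotopy formulation}
Let $X,Y$ be dg rings and $E$ an $(X,Y)$-bimodule with a distinguished cycle $1$ of degree zero. The homotopy fiber product $X\times^h_EY$ consists of triples $(a,b,e)$ with $|e|=|a|+1=|b|+1$, and is a dg ring under
\begin{align*}
 \p(a,b,e)&=(\p a,\p b,a1-1b-\p e),\\
 (a,b,e)(a',b',e')&=(aa',bb',(-1)^{|a|}ae'+eb').
\end{align*}
Such rings also occur in the work of Land and Tamme \cite{LT}.

Let $\cE\subset\Om Q$ be the open set of loops which do not meet $K$ after leaving $N$ for the first time. Then $C_*(\cE)$ is a $(C_*(\Om N),C_*(\Om M))$-bimodule, with the constant loop as distinguished cycle. A loop in $\cE$ can be cut into a path in $N$ followed by a path in $M$, and the possible cutting times form an interval. So $\cE$ is weakly equivalent to the homotopy fiber of $N\cap M\to N\times M$, and
\begin{equation}\label{eq:E}
 C_*(\cE)\simeq C_*(\Om N)\otimes^L_{C_*(\Om(N\cap M))}C_*(\Om M).
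\end{equation}

\begin{prop}\label{prop:pullback}
The dg ring $\cS(Q,K)$ is quasi-isomorphic to
\[
 C_*(\Om N)\times^h_{C_*(\cE)}C_*(\Om M),
\]
compatibly with the maps from $C_*(\Om(N\cap M))$.
\end{prop}

\begin{proof}
For a complex $\cF$ of sheaves on $\Om Q$, let $C(\cF)$ be the normalized total complex of $\bigoplus_\sigma\Gamma(\Delta^j,\sigma^*\cF)$. Barycentric subdivision is naturally chain homotopic to the identity. So, up to quasi-isomorphism, we may pass to the direct limit under iterated subdivision. In the limit the construction is exact in $\cF$, because a section of a quotient sheaf lifts over each simplex of a fine subdivision. Hence $C$ takes short exact sequences to exact triangles. Filtering by $j$, we see that it also preserves quasi-isomorphisms. If $W$ is open and $\Z_W$ is the extension by zero, then $C(\Z_W)=C_*(W)$.

The space of loops with $\ell$ marks projects properly to $\Om Q$. Therefore $\widehat\cS=C(\widehat\cF)$ and $\cS=C(\cF)$ for complexes of sheaves $\cF\subset\widehat\cF$, and the stalk of $\widehat\cF$ at $\gamma$ is the complex of weights on the single loop $\gamma$. If $\gamma^{-1}(K)$ is nonempty, then inserting its minimum as first mark contracts this complex. Thus $\Z_{\Om M}\to\widehat\cF$ is a quasi-isomorphism.

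Let $\cF^+\subset\cF$ be the part with $\ell\ge1$, and put $\cG=\widehat\cF/\cF^+$. The stalk of $\cG$ is the same kind of complex, with all marks restricted to times after the first exit from $N$. Thus $\Z_\cE\to\cG$ is a quasi-isomorphism as well. There is an exact sequence
\[
 0\to\cF\to\Z_{\Om N}\oplus\widehat\cF\to\cG\to0,
\]
and concatenation makes $C(\cG)$ a $(C_*(\Om N),\widehat\cS)$-bimodule. We obtain quasi-isomorphisms of dg rings
\[
 \cS\longrightarrow C_*(\Om N)\times^h_{C(\cG)}\widehat\cS\longleftarrow C_*(\Om N)\times^h_{C_*(\cE)}C_*(\Om M).\qedhere
\]
\end{proof}

\subsection{String homology and group rings}\label{ss:model}
Now let $K$ be a framed oriented knot in $\R^3$. Put $\hat\pi=\pi_1(N\cap M)$, so that $R=\Z\hat\pi$, and write
\[
 t=1-\mu,\qquad B=\Z[\lambda^{\pm1}]\cong R/tR.
\]

A \emph{system of lines} $\Gamma$ is a finite disjoint union of properly embedded curves $\ell_j\cong\R$ in $\R^3\setminus\overline N$. We require that they are straight near infinity and that one of them has nonzero linking number with $K$. A sphere in $M\setminus\Gamma$ bounds a ball in $\R^3$ which misses $\Gamma$, and so also misses $K$. By the Sphere Theorem, $M\setminus\Gamma$ is aspherical. Let $G$ be its fundamental group and $\zeta_j\in G$ a meridian of $\ell_j$. Linking numbers show that $\hat\pi\to G$ is injective and that each $\zeta_j$ has infinite order. Define
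\begin{gather*}
 A_\Gamma=\Z G\langle h_1,h_2,\dots\rangle/(h_j^2,\ h_j\zeta_j-\zeta_jh_j),\qquad |h_j|=1,\quad\p h_j=1-\zeta_j,\\
 \fT=\fT_\Gamma=R+tA_\Gamma=B\oplus tA_\Gamma\subset A_\Gamma .
\end{gather*}
Also define the graded ring
\[
 \fR_*=\{(r\bmod t,\ r+ta)\mid r\in R,\ a\in\Z\pi\langle x\rangle\}\subset B\times\Z\pi\langle x\rangle .
\]
Additively, $\fR_*=B\oplus t\,\Z\pi\langle x\rangle$. If $K$ is knotted, then $\hat\pi$ injects into $\pi$, so the projection of $\fR_*$ to the second factor is injective. Thus the next result implies Proposition~\ref{prop:answer}.

\begin{prop}\label{prop:model}
For every $\Gamma$, the dg ring $\fT_\Gamma$ is quasi-isomorphic to $\cS(\R^3,K)$, compatibly with the maps from $R\simeq C_*(\Om(N\cap M))$. Its homology is $\fR_*$.
\end{prop}

\begin{proof}
The functor $C_*(\Om\,\cdot\,)$ takes homotopy pushouts of pointed connected spaces to homotopy pushouts of dg rings. This is the construction of Adams and Hilton \cite{AH}; in this generality it follows from the equivalence between such spaces and simplicial groups. Up to homotopy, $M$ arises from $M\setminus\Gamma$ by attaching $2$-cells along the $\zeta_j$. So $C_*(\Om M)\simeq\Z G\langle h_1,h_2,\dots\rangle$, with the $h_j$ adjoined freely.

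The dg ring $\Z[\zeta^{\pm1}]\langle h\rangle$ and its quotient by $h^2$ and $h\zeta-\zeta h$ both have homology $\Z$. Both are free on each side over $\Z[\zeta^{\pm1}]$ and contain it as a bimodule summand, and the same holds for $\Z G$. Filtering the amalgamated products by word length, we find that the relations in $A_\Gamma$ can be imposed one line at a time without changing the homology. Hence $A_\Gamma\simeq C_*(\Om M)$.

The $R$-module $A_\Gamma$ is free in each degree. By \eqref{eq:E} and Proposition~\ref{prop:pullback}, $\cS$ is quasi-isomorphic to $B\times^h_{A_\Gamma/tA_\Gamma}A_\Gamma$. Since $A_\Gamma\to A_\Gamma/tA_\Gamma$ is onto, we may use the strict fiber product, which is $\fT$.

Finally, $M\simeq(S^3\setminus K)\vee S^2$, and $S^3\setminus K$ is aspherical. So $H_*(A_\Gamma)=\Z\pi\langle x\rangle$. Multiplication by $t$ is an isomorphism of complexes $A_\Gamma\to tA_\Gamma$, which gives $H_*(\fT)=\fR_*$.
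\end{proof}

We record some properties of $\fR_*$. Write $\fR=\fR_0$ and $I=t\,\Z\pi\subset\fR$, so that $\fR/I=B$. Identify $I$ with $\Z\pi$ by $ta\leftrightarrow a$. Then $\fR$ acts on $I$ from the left and from the right through two ring homomorphisms
\begin{equation}\label{eq:two}
 \fR\to\Z\pi,\qquad ta\mapsto at\quad\text{and}\quad ta\mapsto ta,
\end{equation}
both extending the natural map on $R$. The meridian normally generates $\pi$, so $\Z\pi\,t\,\Z\pi$ is the augmentation ideal $\fa$ of $\Z\pi$. It follows that
\begin{equation}\label{eq:facts}
 I^2=t\fa,\qquad (\lambda-1)\fR_2\subset I\fR_2,\qquad \fR_2(\lambda-1)\subset\fR_2I .
\end{equation}
Moreover $\fR_1=t\,\Z\pi\,x\,\Z\pi\cong I\otimes I$ as a bimodule, where $\fR$ acts on the first factor from the left and on the second from the right. Unadorned tensor products are over $\Z$.

\subsection{Recovering the knot}\label{ss:complete}
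Knot groups are left-orderable \cite{BRW}. Hence $\Z\pi$ has no zero divisors, and its units are $\pm\pi$.

\begin{lemma}\label{lem:end}
\begin{enumerate}
\item The ideal $I$ is the sum of the images of all right $\fR$-module maps $\fR_1\to\fR$.
\item Every endomorphism of the right $\fR$-module $I$ has the form $ta\mapsto tca$ for a unique $c\in\Z\pi$. Thus $\End_\fR(I)\cong\Z\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As a right module, $\fR_1$ is a direct sum of copies of $I$. A right module map $I\to B$ factors through $I/I^2=\Z$, on which $\lambda$ acts trivially. Since $\lambda-1$ acts injectively on $B$, the map is zero. So every right module map $I\to\fR$ has image in $I$.

(2) For the unknot, $I$ is generated by $t$ and the claim is clear. Otherwise, view the endomorphism as an additive map $\varphi\colon\Z\pi\to\Z\pi$. It satisfies $\varphi(atb)=\varphi(a)tb$, so its restriction to $\fa$ is right $\Z\pi$-linear. Let $M_0$ be the compact exterior of $K$ in $S^3$. Its universal cover is contractible and has boundary a union of planes. By duality,
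\[
 \operatorname{Ext}^1_{\Z\pi}(\Z,\Z\pi)=H^1(M_0;\Z\pi)=H_2(\widetilde M_0,\p\widetilde M_0)=0.
\]
So $\varphi|_\fa$ is left multiplication by some $c$. Then $(\varphi(a)-ca)t=0$ for all $a$, and hence $\varphi(a)=ca$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complete}]
By Theorem~\ref{thm:main} we are given $\fR$ and $\fR_1$. Lemma~\ref{lem:end} recovers $I$, and then $\Z\pi$. From here we proceed as in \cite{ENS}. The group $\pi$ is the unit group of $\Z\pi$ modulo $\pm1$. Left multiplication by $\lambda$ and $\mu$ on $I$ gives the framed longitude and the meridian in $\pi$. Abelianization gives the framing. By Waldhausen's theorem \cite{Wa}, the group together with the meridian and the Seifert longitude determines the oriented knot.

Suppose now that the map from $R$ is not given. We still recover $\pi$, so we may assume that $K$ is knotted. Reduction modulo $t\,\Z\pi$ shows that the units of $\fR$ are $\pm\hat\pi$. Those congruent to $1$ modulo $I$ are the powers of $\mu$. The Seifert longitude generates $\hat\pi\cap[\pi,\pi]$. So we recover the meridian and the longitude, each up to inversion, and hence $K$ up to mirroring and reversal.
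\end{proof}

This last ambiguity cannot be removed, because $\fR_*$ does not change when $\lambda$ or $\mu$ is inverted.

\subsection{Other ambient manifolds}\label{ss:general}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By \cite[Theorem 1.1]{GPS}, the idempotent-completed wrapped Fukaya category of $T^*Q$ stopped at $\Lambda_K$ is opposite to the category of compact objects among sheaves on $Q$ with microsupport at infinity in $\Lambda_K$. The linking disk corresponds to a corepresentative of the microstalk functor. As $\Lambda_K=-\Lambda_K$, the word ``opposite'' can be omitted \cite[Remark 1.2]{GPS}.

The sheaves in question are those which are locally constant on $K$ and on $M$ \cite[Proposition 8.4.1]{KS}. They are equivalent to representations of the exit path category of this stratification \cite[Theorem A.9.3]{Lu}. Let $P_K$ and $P_M$ corepresent the stalks at a point $z\in K$ and at a point $x_0$ in the normal disk at $z$. The space of exit paths from $z$ to $x_0$ is weakly equivalent to $\cE$. Thus
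\begin{gather*}
 \End(P_K)\simeq C_*(\Om N),\qquad\End(P_M)\simeq C_*(\Om M),\\
 \Hom(P_M,P_K)\simeq C_*(\cE),\qquad\Hom(P_K,P_M)\simeq0,
\end{gather*}
and composition is concatenation. An open half-ball on one side of a hypersurface containing $K$ is contractible and lies in $M$. So the microstalk is, up to a shift, the fiber of the generization map from the stalk at $z$ to the stalk at $x_0$. It is corepresented by the cone of the map $P_M\to P_K$ given by $1\in C_*(\cE)$. The endomorphism ring of this cone is the homotopy fiber product in Proposition~\ref{prop:pullback}.
\end{proof}

\section{Roadmap to the proof of Theorem~\ref{thm:main}}\label{sec:road}

By Proposition~\ref{prop:model} we may replace $\cS$ by $\fT_\Gamma$ for any convenient system of lines. The proof then has three steps.

{\bf Step 1.} In Section~\ref{sec:braid} we show that the braid formula of \cite{EENS} gives a dg ring quasi-isomorphic to $\fT$. This already proves that the two homologies are abstractly isomorphic. It also shows that $\fT$ has a finite model with generators of degree at most two.

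{\bf Step 2.} In Section~\ref{sec:chain} we define $F\colon\cA\to\fT$ by counting disks whose boundary crosses $\Gamma$. The results of \cite{CELN} show that $F$ is bijective on $H_0$ and surjective on $H_1$. To control the chords of index two, we take for $\Gamma$ a hairpin around each of their end points. The length estimate for disks then shows that $F$ is triangular on these chords.

{\bf Step 3.} In Section~\ref{sec:iso} we linearize. By Step 1, the failure of $F$ to be a quasi-isomorphism is measured by one square matrix. We use Step 2 to invert it.

\section{The braid description of the knot algebra}\label{sec:braid}

Write $K$ as the closure of an $n$-strand braid, and let $\Gamma$ be the braid axis. By \cite[Theorem 1.1]{EENS}, a Legendrian isotopy of $\Lambda_K$ turns $\cA$ into the following dg ring $\cA^{\rm br}$. Its generators are the off-diagonal entries of $n\times n$ matrices $\bA$ and $\bB$, in degrees $0$ and $1$, and all entries of matrices $\bC$ and $\bE$, in degrees $1$ and $2$. We write $-\mu$ for the meridian variable of \cite{EENS}, so that $\bA_{ii}=1-\mu$ and $\bB_{ii}=0$. Let $\bl={\rm diag}(\lambda_1,\dots,\lambda_n)$, where $\lambda_1$ is their longitude variable and $\lambda_j=1$ for $j>1$. Then $\p\bA=0$ and
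\begin{align*}
 \p\bB&=\bL\bA\bR-\bl^{-1}\bA\bl,\\
 \p\bC&=\bA\bl+\bA\bR,\\
 \p\bE&=\bB\bR^{-1}+\bB\bl^{-1}-\bL\bC\bl^{-1}+\bl^{-1}\bC\bR^{-1}.
\end{align*}

We describe the matrices $\bL,\bR$ through the braid action of Gelfand, MacPherson and Vilonen \cite{GMV}, whose relevance here was observed in \cite{BEY}. Let $\cD$ be the linear category with objects $0,\dots,n$, generated by $q_i\colon i\to0$ and $p_i\colon0\to i$ for $1\le i\le n$, with the elements $\mu_i=1-p_iq_i$ inverted. Then $m_i=1-q_ip_i$ is invertible too. The $k$th generator of the braid group acts by
\[
 q_k\mapsto m_kq_{k+1},\quad q_{k+1}\mapsto q_k,\quad p_k\mapsto p_{k+1}m_k^{-1},\quad p_{k+1}\mapsto p_k,
\]
and fixes the other generators. Substituting $\bA_{ij}=p_iq_j$ and $m_k^{-1}=1+q_k\mu_k^{-1}p_k$ gives the formulas of \cite[Section 1.2]{EENS}. Let $\phi$ be the automorphism of our braid. For the column $p=(p_i)$ and the row $q=(q_j)$, the matrices are defined by $\phi(p)=\bL p$ and $\phi(q)=q\bR$, after setting all $\mu_i=\mu$. In particular, $\phi(\bA)=\bL\bA\bR$.

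\begin{prop}\label{prop:braid}
There is a quasi-isomorphism $f\colon\cA^{\rm br}\to\fT_\Gamma$ which maps the coefficient ring isomorphically onto $R$.
\end{prop}

\begin{proof}
{\em Construction of $f$.}
On the $m_i$, the map $\phi$ is the Artin automorphism of the free group $\FG=\langle m_1,\dots,m_n\rangle$. By induction on the length of the braid,
\[
 \phi(q_j)=w_jq_{\tau(j)},\qquad\phi(p_j)=p_{\tau(j)}w_j^{-1}
\]
for some $w_j\in\FG$ and an $n$-cycle $\tau$. We have $G=\FG\rtimes\langle\zeta\rangle$ with $\zeta m\zeta^{-1}=\phi(m)$, where $\zeta$ is a meridian of the axis, and $\mu=m_1$. Orientation conventions do not matter here, since $\fT$ is unchanged by mirroring and reversal.

Put $g_1=1$. Going backwards along the cycle $\tau$, define $g_j\in\pm G$ and finally $\lambda_1\in\pm G$ by
\[
 w_jg_{\tau(j)}=-\zeta g_j\lambda_j .
\]
Then $g_j\mu g_j^{-1}=m_j$, and $\lambda_1$ commutes with $\mu$. The exponents of $\zeta$ in the $g_j$ are $0,-1,\dots,-(n-1)$ in some order, and its exponent in $\lambda_1$ is $-n$. The centralizer of $\mu$ in $\FG$ is $\langle\mu\rangle$, so $\lambda_1$ is a longitude up to sign and inversion. We use this to identify the coefficient ring with $R$. Since $\fT$ does not depend on the framing, we may take $B=\Z[\lambda_1^{\pm1}]$ in this proof.

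Let $\bp$ be the column $(tg_i^{-1})$ and $\bq$ the row $(g_j)$. They define a functor $\cD\to\Z G$ taking $m_i$ to $m_i$ and $\mu_i$ to $\mu$. Hence
\[
 \bq\bR=-\zeta\bq\bl,\qquad\bL\bp=-\bl^{-1}\bp\zeta^{-1}.
\]
Put
\[
 f(\bA)=\bp\bq,\qquad f(\bB)=0,\qquad f(\bC)=\bp h\bq\bl,\qquad f(\bE)=0 .
\]
Then $f(\p\bB)=0$ and $f(\p\bC)=\bp(1-\zeta)\bq\bl$. Also $f(\p\bE)=\bl^{-1}\bp(\zeta^{-1}h-h\zeta^{-1})\bq=0$. So $f$ is a chain map.

\smallskip
{\em The generators $\bA$ and $\bB$.}
Let $\cA'$ be the dg subring which they generate over $R$. We claim that $f\colon\cA'\to\fT_0$ is a quasi-isomorphism. It suffices to prove this for the rings of $n\times n$ matrices. Let $E_{ij}$ be the matrix units, let $R_0$ be the ring of diagonal matrices over $\Z[\mu^{\pm1}]$, and for $i\ne j$ put
\[
 \alpha_{ij}=\bA_{ij}E_{ij},\qquad\beta_{ij}=\bB_{ij}E_{\tau(i)\tau(j)},\qquad\bZ=\sum_k\lambda_k^{-1}E_{\tau(k)k}.
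\]
The tensor algebra $\cD_+$ over $R_0$ on the $\alpha_{ij}$ is the part of $\cD$ on the objects $1,\dots,n$. So $\phi$ acts on it, and $\p\beta_{ij}=\phi(\alpha_{ij})-\bZ\alpha_{ij}\bZ^{-1}$.

As $\tau$ is an $n$-cycle, $M_n(R)=\bigoplus_kR_0\bZ^k$. Hence $M_n(\cA')=\bigoplus_k\mathcal U\bZ^k$, where $\mathcal U$ is the tensor algebra over $R_0$ on all $\alpha^{(k)}=\bZ^k\alpha\bZ^{-k}$ and $\beta^{(k)}=\bZ^k\beta\bZ^{-k}$. Consider the subalgebra generated by the $\alpha^{(k)}$ with $-m\le k\le m$ and the $\beta^{(k)}$ with $-m\le k<m$. By a triangular change of generators, it is freely generated by $\alpha^{(-m)}$, the $\beta^{(k)}$ and their boundaries. So its homology is the tensor algebra on $\alpha^{(-m)}$, and $\alpha^{(0)}$ represents $\phi^m(\alpha)^{(-m)}$. Since $\phi$ is an automorphism, the inclusion of $\cD_+$ is a quasi-isomorphism. Letting $m\to\infty$ gives
\[
 H_*(M_n(\cA'))=\bigoplus_k\cD_+\bZ^k .
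\]

Now conjugate $M_n(\fT_0)$ by ${\rm diag}(g_i)$. The resulting ring has $(i,j)$ entries in $g_iBg_j^{-1}\oplus(1-m_i)\Z G$ and is graded by the exponent of $\zeta$. The matrix $\bZ$ becomes a unit of degree one. The entries of degree zero are $\delta_{ij}\Z\oplus(1-m_i)\Z\FG$. The monomial basis of the $(i,j)$ part of $\cD_+$ is mapped to the elements
\[
 m_{i_1}^{k_1}(1-m_{i_1})\cdots m_{i_{r-1}}^{k_{r-1}}(1-m_{i_{r-1}})\,m_{i_r}^{k_r},\qquad i_1=i,\quad i_r=j,\quad i_s\ne i_{s+1}.
\]
These form a basis of $\delta_{ij}\Z\oplus(1-m_i)\Z\FG$, by the normal form in the free product of the augmented rings $\Z[m_i^{\pm1}]$. The claim follows.

\smallskip
{\em The generators $\bC$ and $\bE$.}
Give them weights $1$ and $2$ and filter by weight. By the claim and the K\"unneth formula, we may replace $\cA^{\rm br}$ by $\fT_0\langle\bC,\bE\rangle$.

The kernel $J$ of $\Z G\to\Z[\zeta^{\pm1}]$ equals both $\bigoplus_j(1-m_j)\Z G$ and $\bigoplus_j\Z G(1-m_j)$. The exponents of $\zeta$ in the $g_j$ represent all residues modulo $n$. It follows that
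\begin{equation}\label{eq:free}
 \Z G=\bigoplus_jg_j\fT_0,\qquad t\,\Z G=\bigoplus_i\fT_0\,tg_i^{-1}.
\end{equation}
In particular, multiplication $\Z G\otimes_{\fT_0}t\,\Z G\to J$ is bijective. Since $\Z G=\Z[\zeta^{\pm1}]\oplus J$, the graded ring $\fT$ is the tensor algebra over $\fT_0$ of
\[
 \fT_1=t\,\Z G\otimes_{\Z[\zeta^{\pm1}]}\Z G .
\]

Filter $\fT_0\langle\bC,\bE\rangle$ by the number of letters $\bC,\bE$, and filter $\fT$ by degree. The first graded ring is the tensor algebra of a two-term complex of free bimodules. By \eqref{eq:free} we can identify both terms with $t\,\Z G\otimes\Z G$, matching $\bl\bE$ and $\bC\bl^{-1}$ with $\bp\otimes\bq$. The differential becomes
\[
 a\otimes b\mapsto a\zeta^{-1}\otimes b-a\otimes\zeta^{-1}b .
\]
This map is injective, and $f$ identifies its cokernel with $\fT_1$. All these bimodules are free as left $\fT_0$-modules, so $f$ is a quasi-isomorphism on each tensor power.
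\end{proof}

\section{The chain map defined by holomorphic disks}\label{sec:chain}

\subsection{Broken strings and disks}\label{ss:recall}
We take $K$ real analytic and generic, and recall what we need from \cite{CELN}. Reeb chords correspond to oriented binormal chords of $K$. The degree $|a|\in\{0,1,2\}$ of a chord is its Morse index for the distance function on $K\times K$, and $L(a)$ denotes its length. The contact complex in \cite[Section 6.2]{CELN} has coefficients in chains of paths on $\Lambda_K$. Passing to homotopy classes of paths is a quasi-isomorphism onto $\cA$.

A broken string consists alternately of paths in $N$ and paths in $\R^3$, called $N$-strings and $Q$-strings, joined at points of $K$. The differential on $C_*(\Sigma)$ is $D=\p+\delta_Q+\delta_N$, where $\delta_Q$ and $\delta_N$ insert a short spike wherever a string crosses $K$. We use three facts.

\begin{enumerate}
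\item[(A)] The spaces $\cM_\ell(a)$ of holomorphic disks with one positive puncture at $a$ and $2\ell$ switches between $\R^3$ and $L_K$ are transversely cut out, of dimension $|a|$. They are empty for large $\ell$ and have compactifications with corners. The chain $\Phi(a)$ is given by the boundary values of these disks, modified by spikes in a small collar, and $\Phi$ is a chain map \cite[Theorems 6.5, 6.7, 6.13 and Proposition 6.12]{CELN}.
\item[(B)] The total length of the $Q$-strings of such a disk is at most $L(a)$. Equality holds only for the half-strip $u_a$ over the chord \cite[Propositions 6.14 and 8.9]{CELN}.
\item[(C)] In small length windows, $\Phi$ is bijective on $H_0$ and surjective on $H_1$ \cite[Proposition 7.16]{CELN}.
\end{enumerate}

The induction which derives Theorem~\ref{thm:old} from (C) also shows that
\begin{equation}\label{eq:onto}
 \Phi_*\colon\Hc_1(K)\to H_1(\Sigma)\quad\text{is surjective}.
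\end{equation}
Indeed, apply the four lemma to the exact sequences
\[
 H_1^{[0,r)}\to H_1^{[0,r')}\to H_1^{[r,r')}\to H_0^{[0,r)}
\]
for the two complexes, where $[r,r')$ is a small window.

\subsection{Crossing a system of lines}
Let $\Gamma$ be a system of lines. A generic broken string disjoint from $\Gamma$ determines a word with letters $\alpha_i\in\hat\pi$ for its $N$-strings and $x_i\in G$ for its $Q$-strings. Put
\[
 \psi=\alpha_1\,tx_1\,\alpha_2\,tx_2\cdots\alpha_{\ell+1}\in\fT_0 .
\]
Apply \cite[Propositions 2.9, 2.15 and 2.21]{CELN} to the manifold $\R^3\setminus\Gamma$. They show that $\psi$ is well defined and multiplicative, and that it satisfies the skein relations. That is, $\psi(DS)=0$ for every generic $1$-chain $S$ which misses $\Gamma$.

Suppose that a $Q$-string crosses $\ell_j$. The two ways of pushing it off have classes $gg'$ and $g\zeta_jg'$, where $g$ and $g'$ come from the parts before and after the crossing. The pair $(g,g')$ is determined up to $(g\zeta_j^k,\zeta_j^{-k}g')$, so $gh_jg'\in A_\Gamma$ is well defined. For a string with $k$ crossings, we insert a letter $h_j$ into $\psi$ in this way at each crossing. We call the result $w\in\fT_k$ the \emph{word} of the string.

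A generic chain $S$ of dimension $k\le2$ is in \emph{general position} if the following holds. The parameter values at which a $Q$-string meets $\Gamma$ form a generically immersed hypersurface. This hypersurface is transverse to the faces, and to the strata where a string meets $K$ or has vanishing normal derivative at a switch. Then finitely many strings in $S$ have $k$ crossings. Define
\[
 \Psi(S)=\sum\pm w\in\fT_k
\]
as the sum over these strings, with the signs fixed in the next proof. This is a discrete analogue of Chen's iterated integrals.

\begin{lemma}\label{lem:Psi}
We have $\p\Psi(S)=\Psi(DS)$. Moreover, $\Psi$ is multiplicative on products of total dimension at most one.
\end{lemma}

\begin{proof}
For $k=1$, the value of $\psi$ jumps by $\pm\p w$ at a crossing with $\Gamma$, and we give $w$ this sign. The jumps at crossings with $K$ are cancelled by $\delta_Q+\delta_N$. Multiplicativity is immediate from the definition.

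For $k=2$, the expression $\Psi(DS)$ is additive under subdivision of the parameter domain. So it suffices to compute it on small cells. Along a branch of the crossing curve, the word is constant except where the string meets $K$ or meets $\Gamma$ a second time. Cells without such points contribute zero. A cell in which the crossing curve meets a wall of strings through $K$ contributes the three terms of a skein relation, with a letter $h_j$ inserted elsewhere in the word. These sum to zero.

Near a point where the normal derivative at a switch vanishes, the strings miss $\Gamma$. There \cite{CELN} replace two short arcs of $(\delta_Q+\delta_N)S$ by a nearby path. We regard the small disk of strings between them, on which there are no further intersections with $K$, as part of $S$.

Finally, consider a small square around a double crossing with word $w=gh_ig'h_jg''$, where now $g,g',g''\in\Z G$. Its four sides contribute
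\[
 \pm\bigl(g(1-\zeta_i)g'h_jg''-gh_ig'(1-\zeta_j)g''\bigr)=\pm\p w,
\]
and we give $w$ this sign.
\end{proof}

Finitely many chains can always be put in general position. Move $\Gamma$ slightly off the $0$-chains that occur, and then perturb the $Q$-strings slightly outside $N$. This does not change their intersections with $K$. Two small perturbations of a $1$-chain cobound a $2$-chain, so by Lemma~\ref{lem:Psi} their images under $\Psi$ differ by a boundary. We perturb the chains $\Phi(a)$ by induction on $|a|$ and on the number of switches, which preserves the chain map equation.

\begin{definition}
Let $F\colon\cA\to\fT_\Gamma$ be the ring homomorphism which is the identity on $R$ and satisfies $F(a)=\Psi(\Phi(a))$ for every chord $a$.
\end{definition}

Thus $F(a)$ counts disks with positive puncture at $a$ whose boundary crosses $\Gamma$ exactly $|a|$ times.

\begin{lemma}\label{lem:low}
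The map $F$ is a chain map. It is bijective on $H_0$ and surjective on $H_1$. In degree one, $\ker\Phi_*\subset\ker F_*$.
\end{lemma}

\begin{proof}
The map $\Psi$ vanishes on families of positive dimension in which only $N$-strings move. So $\Psi\Phi$ factors through $\cA$ in degrees at most one, and equals $F$ there. By (A) and Lemma~\ref{lem:Psi}, $F$ is a chain map and $\ker\Phi_*\subset\ker F_*$.

In degree zero, $\Psi$ induces the isomorphism $H_0(\Sigma)\cong B\oplus t\,\Z\pi$ of \cite[Proposition 2.18]{CELN}. So $F$ is bijective on $H_0$ by Theorem~\ref{thm:old}.

A cycle in $\fT_1$ is a sum of terms $\pm t\,gh_jg'$ with $g,g'\in G$. Realize each term by a path of strings with a single $Q$-string, which crosses $\ell_j$ once and does not cross $K$. Since the sum is a cycle, the classes of the end points cancel in pairs in $\Z G$. Join the paired end points by paths which cross neither $K$ nor $\Gamma$. This gives a $D$-cycle whose image under $\Psi$ is the given cycle. Surjectivity on $H_1$ now follows from \eqref{eq:onto}.
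\end{proof}

\subsection{Chords of index two}
Let $e$ be a chord of index two from $p$ to $q$. The following is the usual second variation argument in Floer theory of cotangent bundles; compare \cite{AS}.

\begin{lemma}\label{lem:ev}
The map $\cM_1(e)\to K\times K$ which records the end points of the $Q$-string is a local diffeomorphism at $u_e$.
\end{lemma}

\begin{proof}
Let $u_s$ be a curve in $\cM_1(e)$ through $u_e$ with tangent vector $\xi\ne0$, and let $L_s$ be the length of its $Q$-string. Off the zero section, the Liouville and Reeb fields span a foliation of $T^*\R^3$ whose leaves correspond to oriented lines in $\R^3$. Let $\varpi$ be the projection to the space of lines. The Stokes argument in \cite[Lemma 8.8 and Proposition 8.9]{CELN} shows that, for each compact disk $\Delta$ in the interior of the domain,
\[
 L(e)-L_s\ \ge\ c\int_\Delta|d(\varpi\circ u_s)|^2
\]
for some $c>0$ and all small $s$.

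The map $\varpi\circ u_e$ is constant. Suppose that its first variation $d\varpi(\xi)$ is also constant. By the boundary conditions, this variation is tangent both to the family of lines normal to $K$ near $p$ and to the corresponding family near $q$. These families are transverse because $e$ is nondegenerate, so $d\varpi(\xi)=0$. Then $\xi$ is tangent to the half-strip. It comes from a holomorphic vector field on the disk which is tangent to the boundary and vanishes at the three punctures. Hence $\xi=0$, a contradiction.

Therefore $L_s\le L(e)-c's^2$ for some $c'>0$. If the end points did not move to first order, their distance would be $L(e)-o(s^2)$, because $(p,q)$ is a critical point. This is impossible, since $L_s$ is at least that distance. So the differential is injective, and both manifolds have dimension two.
\end{proof}

We now choose $\Gamma$. For generic $K$, distinct unoriented binormal chords have distinct lengths. They span disjoint lines, which meet $K$ only at the end points of the chords. For each chord of index two and each of its end points $p$, consider the ray which prolongs the chord beyond $p$. Let $\ell_p$ be the curve at distance $\eta$ from this ray in the plane normal to $K$ at $p$, slightly smoothed. It is a hairpin which goes once around $K$ and crosses the chord at distance $\eta$ from $p$. For small $\eta$ and thin $N$, the $\ell_p$ form a system of lines. It is nonempty because the longest chord has index two.

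Write $\bar g\in\pi$ for the image of $g\in G$. For a chord $e$ of index two from $p$ to $q$, define $c_e\colon\fT_2\to I\otimes I$ by
\[
 c_e(t\,g_0h_pg_1h_qg_2)=t\bar g_0\otimes t\bar g_2\qquad(g_0,g_1,g_2\in G),
\]
and by zero on monomials with any other ordered pair of letters $h$. This is a map of $\fT_0$-bimodules. It vanishes on $\p\fT_3$ because $\bar\zeta_j=1$. It vanishes on $\fT_1\fT_1$, because a factor $t$ between the two letters $h$ is sent to zero.

\begin{lemma}\label{lem:triangular}
Let $\eta$ be sufficiently small, and let $e,e'$ be chords of index two. Then:
\begin{enumerate}
\item $c_e(F(e'))=0$ if $e'\ne e$ and $L(e')\le L(e)$;
\item $c_e(F(e))=\pm tg\otimes tg'$ for some $g,g'\in\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the two crossings of a broken string lie on different $Q$-strings, then its word has a factor $t$ between the letters $h$. So only strings in which a single $Q$-string meets first $\ell_p$ and then $\ell_q$ contribute to $c_e$. Such a $Q$-string has length at least $L(e)-2\eta$, up to the small perturbations above. By (B), there are none if $L(e')<L(e)$ and $\eta$ is small.

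If $L(e')=L(e)$, then $e'$ is $e$ or its reverse. By (B) and compactness, every contributing disk lies in a neighborhood of $u_{e'}$ which shrinks with $\eta$. Its $Q$-string is thus $C^1$-close to the chord $e'$. For the reverse chord the hairpins are met in the wrong order, which proves (1).

Let $e'=e$. A $Q$-string near the chord leaves the tube of radius $\eta$ around $K$ near $p$, and enters it again near $q$. It meets $\ell_p$ and $\ell_q$ exactly when these two points lie in the normal planes at $p$ and $q$. Their positions along $K$ define a map from a neighborhood of $u_e$ to $K\times K$, which takes $u_e$ to $(p,q)$. As $\eta\to0$ it converges in $C^1$ to the end point map. By Lemma~\ref{lem:ev}, $u_e$ is the only solution, and it is transverse. It has a single $Q$-string, so its word is one monomial. This proves (2).
\end{proof}

\section{Proof of the isomorphism in all degrees}\label{sec:iso}

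We show that $F$ is a quasi-isomorphism for the system of hairpins above. Together with Proposition~\ref{prop:model}, this proves the first assertion of Theorem~\ref{thm:main}. The assertion about $\Phi$ then follows from \eqref{eq:onto} and Lemma~\ref{lem:low}.

\subsection{Linearization}
Identify $H_0(\cA)$ with $\fR$ by means of $F$, and put $\fR^e=\fR\otimes\fR^{\rm op}$. Factor $F$ as
\[
 \cA\subset\widetilde\cA\xrightarrow{\ \simeq\ }\fT,
\]
where $\widetilde\cA$ is obtained by freely adjoining generators. By Lemma~\ref{lem:low}, we can take all new generators of degree at least two.

For a dg ring $\mathcal X$ freely generated over $R$ with $H_0(\mathcal X)=\fR$, let $P(\mathcal X)$ be the complex of free $\fR$-bimodules on its generators, with the linearized differential. It is the homotopy fiber of
\[
 \fR\otimes^L_R\fR\to\fR\otimes^L_{\mathcal X}\fR .
\]
So its homotopy type depends only on the quasi-isomorphism type of $R\to\mathcal X$. Put $C=P(\widetilde\cA)/P(\cA)$.

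Suppose that $H_j(\widetilde\cA/\cA)=0$ for $j<k$, where $k\ge2$. Then the new generators can be taken of degree at least $k$. Comparing presentations gives
\[
 H_k(\widetilde\cA/\cA)=\operatorname{coker}(C_{k+1}\to C_k)=H_k(C).
\]
Hence it suffices to prove that $C$ is acyclic. The case $k=2$ gives an exact sequence of bimodules
\begin{equation}\label{eq:Z}
 \fR_2\to Z\to H_1(\cA)\xrightarrow{F_*}\fR_1,\qquad Z:=H_2(C).
\end{equation}

The complex $P(\cA)$ is finite and free, lies in degrees $0,1,2$, and has Euler characteristic $\chi(K\times K)-\chi(K)=0$. By Propositions~\ref{prop:model} and~\ref{prop:braid}, $P(\widetilde\cA)$ is homotopy equivalent to $P(\cA^{\rm br})$. This complex is also finite and free in degrees $0,1,2$, with Euler characteristic
\[
 n(n-1)-\bigl(n(n-1)+n^2\bigr)+n^2=0 .
\]
So $C$ is homotopy equivalent to a finite free complex in degrees $0,\dots,3$, with Euler characteristic zero and no homology below degree two. Split off the exact part and add trivial summands. Then $C$ becomes a single square matrix
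\[
 d\colon(\fR^e)^m\to(\fR^e)^m
\]
from degree three to degree two, with cokernel $Z$. For a bimodule $Y$, the induced map $d^*$ on $Y^m$ has kernel $\Hom(Z,Y)$ and cokernel $H^3(C;Y)$.

\subsection{Inverting the matrix}
The bimodule $\fR\otimes\fR$ has a filtration with quotients
\[
 I\otimes I,\qquad B\otimes I,\qquad I\otimes B,\qquad B\otimes B .
\]
It suffices to show that $d^*$ is bijective for each of these. By \eqref{eq:two}, each is the integral group ring of a product of two groups, each equal to $\pi$ or $\Z$. On it, $\fR^e$ acts through a ring homomorphism. By Kaplansky's theorem \cite{Ka}, a square matrix over an integral group ring with a one-sided inverse is invertible.

\smallskip
{\em The bimodule $I\otimes I$.}
Each $c_e$ is a bimodule map which vanishes on products of elements of degree one and on boundaries. So it defines a $2$-cocycle on $P(\widetilde\cA)$, whose restriction to $P(\cA)$ is $e'\mapsto c_e(F(e'))$. For $a,b\in\Z\pi$, the map
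\[
 tg\otimes tg'\mapsto tga\otimes tbg'
\]
is a bimodule endomorphism of $I\otimes I$, and we may compose cocycles with it. By Lemma~\ref{lem:triangular} and descending induction on the length of $e$, every $2$-cochain on $P(\cA)$ is the restriction of a cocycle on $P(\widetilde\cA)$. Since $H^3(P(\widetilde\cA);I\otimes I)=0$, we conclude that $H^3(C;I\otimes I)=0$.

Thus $d$ has a one-sided inverse over $\Z[\pi\times\pi]$, and is invertible there. In particular, $\Hom(Z,I\otimes I)=0$.

\smallskip
{\em Injectivity on $H_1$.}
By Proposition~\ref{prop:braid}, $H_1(\cA)$ is isomorphic to $\fR_1=I\otimes I$, with the bimodule structure possibly twisted by a ring automorphism of $\fR$.

Suppose that $K$ is knotted. The twisted bimodule is $I'\otimes I'$ for an ideal $I'$, so it embeds in $\fR\otimes\fR$. The latter embeds in $I\otimes I$ by $r\otimes r'\mapsto rt\otimes tr'$. Hence the map $Z\to H_1(\cA)$ in \eqref{eq:Z} is zero.

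If $K$ is the unknot, then $\fR^e$ is a commutative Noetherian ring and $\fR_1$ is finitely generated. The map $F_*$ on $H_1$ can be viewed as a surjective semilinear endomorphism of this module, so it is injective.

In both cases \eqref{eq:Z} shows that $Z$ is a quotient of $\fR_2$.

\smallskip
{\em The other three bimodules.}
Let $T$ be one of the corresponding group rings. The cokernel of $d$ over $T$ is $T\otimes_{\fR^e}Z$, a quotient of $T\otimes_{\fR^e}\fR_2$. By \eqref{eq:facts}, it is annihilated by the central element $\lambda-1$ of each tensor factor $B$ of $T$. So it does not change if we replace each such factor by $B/(\lambda-1)=\Z$. The resulting homomorphism $\fR\to\Z$ factors through both homomorphisms \eqref{eq:two}. Therefore the cokernel is obtained by base change from the cokernel over $\Z[\pi\times\pi]$, which is zero. By Kaplansky's theorem, $d$ is invertible over $T$.

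Thus $d$ is invertible over $\fR^e$, the complex $C$ is acyclic, and Theorem~\ref{thm:main} is proved. \qed

\begin{remark}\label{rem:two}
The map $\Phi_*\colon\Hc_2(K)\to H_2(\Sigma)$ is not surjective. The chains of degree three in $C_*(\Sigma)$ are products, so every string occurring in their boundaries passes through the base point at an interior time. Consider small $3$-simplices of loops in $N\setminus K$ which do not pass through the base point at interior times. Their boundaries give uncountably many $2$-cycles which are linearly independent in $H_2(\Sigma)$. On the other hand, $\Hc_2(K)$ is countable. So an isomorphism beyond degree one requires a string complex with chains of higher dimension, such as $\cS$.
\end{remark}

\end{document}
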